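\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\G}{\Gamma}
\newcommand{\A}{\mathcal A}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{A Converse to Reciprocality of Twisted Alexander Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
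Poincar\'e duality makes the twisted Alexander invariants of a knot group reciprocal. We prove a converse. A free-by-cyclic group has a finite-index subgroup whose invariants are reciprocal for all finite-image representations if and only if every attracting lamination of its monodromy is geometric. Among virtually free-by-cyclic groups of deficiency one that do not split over a virtually abelian subgroup, this property singles out exactly the groups of hyperbolic 3-manifolds. An algebraic characterization of hyperbolic knot groups follows.
\end{abstract}

\section{Introduction}

Fox calculus assigns an Alexander polynomial $\Delta(t)$ to any group with a presentation of deficiency one and a nonzero homomorphism to $\Z$. For a knot group the polynomial is reciprocal: $\Delta(t^{-1})$ and $\Delta(t)$ differ by a unit. For other groups it need not be, so reciprocality is a test of whether a group comes from a 3-manifold. The twisted invariants of X.S.~Lin \cite{lin} and M.~Wada \cite{wada} provide one such test for every representation. Must a group that passes all of them come from a 3-manifold?

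We begin with the definitions. Let $\pi=\langle x_0,\dots,x_k\mid r_1,\dots,r_k\rangle$, and let $\e:\pi\to\Z$ be a homomorphism with $\e(x_0)\neq0$. Let $\g:\pi\to{\rm GL}_n\C$ be a representation with finite image. Its {\it dual} $\bar\g$ sends $g$ to the inverse-transpose of $\g(g)$. Applying $g\mapsto t^{\e(g)}\g(g)$ to the Fox derivatives $\partial r_i/\partial x_j$, $1\le i,j\le k$, gives a $kn\times kn$ matrix $M^0_\g$. The {\it Wada invariant} is
$$W_\g(t)=\frac{\det M^0_\g}{\det\,(t^{\e(x_0)}\g(x_0)-I)}.$$
We write $\doteq$ for equality up to a factor $\zeta t^j$, where $\zeta$ is a root of unity.

\begin{definition}
The group $\pi$ is {\it reciprocal} (with respect to $\e$) if
\begin{equation}\label{recip} W_{\bar\g}(t^{-1})\doteq W_\g(t) \end{equation}
for every representation $\g$ with finite image. It is {\it virtually reciprocal} if some finite-index subgroup, presented by the corresponding cover of the presentation complex, is reciprocal.
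\end{definition}

\begin{remark}\label{cover}
The invariant $W_\g(t)$ is the Reidemeister torsion of the presentation complex with coefficients in $\C(t)^n$, and it is zero when that complex is not acyclic \cite{kitano,kl}. The torsion of a finite cover equals the torsion of the base for the induced representation, and induction commutes with taking duals. Hence finite-index subgroups of reciprocal groups are reciprocal.
\end{remark}

J.~Milnor \cite{milnor} derived the symmetry of $\Delta(t)$ from duality for torsion. His argument was extended to orthogonal representations by T.~Kitano \cite{kitano} and to unitary ones by P.~Kirk and C.~Livingston \cite{kl}. J.~Hillman, D.~Silver and S.~Williams \cite{hsw} treated all ${\rm SL}_n\C$ representations of knot groups that are conjugate to their duals, and showed by example that the dual cannot be ignored. The general form is due to S.~Friedl, T.~Kim and T.~Kitayama \cite{fkk}. It says that {\it (\ref{recip}) holds for the torsion of any compact orientable 3-manifold with toroidal boundary, if $\e$ is nonzero on each boundary component.}

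A natural setting for a converse is that of {\it free-by-cyclic} groups $G=F\rtimes_\phi\Z$, where $F$ is free of finite rank at least two and $\phi\in{\rm Out}(F)$. We call the projection $G\to\Z$ the {\it fibration}. Every hyperbolic knot group is virtually free-by-cyclic \cite{wise}, and so are many other groups of deficiency one (Remark \ref{scope}). The exponential growth of $\phi$ is recorded by finitely many {\it attracting laminations}. Such a lamination is {\it geometric} if it comes from a pseudo-Anosov homeomorphism of a surface, in a sense recalled in Section \ref{necessary}.

\begin{remark}\label{simple}
A finite 2-complex with fundamental group $G$ and Euler characteristic $0$ is aspherical. Indeed, Schanuel's lemma gives $\pi_2\oplus(\Z G)^a\cong(\Z G)^a$, and then $\pi_2=0$ by Kaplansky's theorem. The Whitehead groups of free-by-cyclic groups and of knot groups vanish \cite{wald}. So $W_\g(t)$ may be computed from a mapping torus or a knot exterior.
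\end{remark}

J.~Stallings \cite{stallings} used eigenvalues on $H_1(F)$ to show that certain automorphisms are not induced by surface homeomorphisms. M.~Handel and L.~Mosher \cite{hm1}, and independently V.~Guirardel \cite{gui}, proved that a fully irreducible $\phi$ is so induced if and only if both of its limit trees are geometric; see also \cite{ch}. Handel and Mosher also found non-geometric examples that are conjugate to their inverses. For these, neither the stretch factors nor $\Delta(t)$ reveal any asymmetry. More recently E.~Y\"uksel \cite{yuksel} showed that $\phi$ is induced by a homeomorphism of a given surface if it preserves the intersection forms of all the characteristic finite covers. In our question no surface or form is given, and only polynomials are available.

In Section \ref{examples} we give examples. In Section \ref{points} we prove the dynamical result on which the paper rests: if $\phi$ has no periodic conjugacy class, then its powers have arbitrarily many essentially different representatives with unequal numbers of attracting and repelling fixed points.

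In Sections \ref{necessary} and \ref{sufficient} we prove the main result, Theorem \ref{main}: {\it a free-by-cyclic group is virtually reciprocal if and only if every attracting lamination of its monodromy is geometric.} If one lamination is not geometric, then some finite cover has a non-reciprocal ordinary Alexander polynomial.

In Section \ref{manifolds} we consider a virtually free-by-cyclic group $\pi$ of deficiency one. We show that $\pi$ is never reciprocal if it is word-hyperbolic. {\it If $\pi$ does not split over a virtually abelian subgroup, then it is virtually reciprocal if and only if it is the group of a hyperbolic 3-manifold.} This leads to a characterization of hyperbolic knot groups.

Three ideas are borrowed. Y.~Liu \cite{liu} recovered fixed point indices from finite covers by means of conjugacy separability, and S.~Hughes and M.~Kudlinska \cite{hk} adapted his method to free-by-cyclic groups. Dehn filling is used to reach hyperbolic quotients of such groups in \cite{dhkt}. An edge crossed just once by a Nielsen path is the source of asymmetry in \cite{hm1}, as it is here.

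\section{Examples}\label{examples}

Write $G=\langle F,s\mid sus^{-1}=\Phi(u)\rangle$, where $\Phi$ represents $\phi$, and let $\e$ be the fibration. Let $J$ be the image under $\g$ of the Fox Jacobian of $\Phi$. Then
\begin{equation}\label{jac}
W_\g(t)\doteq\frac{\det\,(t\,(I\otimes\g(s))-J)}{\det\,(t\g(s)-I)}.
\end{equation}
For the trivial representation this is $\Delta(t)/(t-1)$, where $\Delta$ is the characteristic polynomial of $\Phi$ on $H_1(F)$.

\begin{example}
Let $F=\langle a,b,c\rangle$, and define $\Phi$ by
$$\Phi(c)=aca^{-1},\qquad \Phi(b)=\Phi(c)\,b\,\Phi(c)^{-1},\qquad \Phi(a)=\Phi(b)\,a\,\Phi(b)^{-1}.$$
Then $\Delta(t)=(t-1)^3$ is reciprocal. Let $\g$ send $s$ to $1$ and each of $a,b,c$ to a root of unity $x$. We find
$$J=\begin{pmatrix} x+(1-x)^3& x(1-x)& x(1-x)^2\\ (1-x)^2&x&x(1-x)\\ 1-x&0&x\end{pmatrix},$$
and so $W_\g(t)\doteq t^2-(3x^2-x^3)t+x^3$, while $W_{\bar\g}(t^{-1})\doteq t^2-(3x-1)t+x^3$. These agree only when $x=1$. For $x=-1$ the invariant is $t^2-4t-1$.
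\end{example}

\begin{example}
The automorphism $a\mapsto b$, $b\mapsto ab$ has $\Delta(t)=t^2-t-1$. Its mapping torus is the group of the non-orientable Gieseking manifold. This group is not reciprocal, but it has the figure-eight knot group as a subgroup of index two. Thus passing to a finite-index subgroup cannot be avoided in Theorem \ref{main}.
\end{example}

\begin{example}
For $a\mapsto a$, $b\mapsto ba$, $c\mapsto ca^2$, the matrix $J$ is block triangular with identity blocks on the diagonal. Hence $W_\g(t)\doteq\det(t\g(s)-I)^2$, and $G$ is reciprocal. S.~Gersten \cite{gersten} showed that $G$ is not a CAT(0) group, so it is not a 3-manifold group \cite{leeb}. Thus Theorem \ref{three} needs a hypothesis about splittings.
\end{example}

\section{Attracting and repelling points}\label{points}

Let $\Phi$ be an automorphism of $F$. A fixed point of $\Phi$ in $\partial F$ is {\it attracting} if it attracts a neighborhood in $F\cup\partial F$, and {\it repelling} if it is attracting for $\Phi^{-1}$. These notions are unchanged when $\Phi$ is restricted to an invariant finite-index subgroup, or to an invariant free factor whose boundary contains the point \cite[Section 1]{gjll}. Let $a(\Phi)$ be the number of $\Fix\Phi$-orbits of attracting fixed points.

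Write $\iota_u$ for conjugation by $u$. The automorphisms $\Phi$ and $\iota_u^{-1}\Phi\iota_u$ are said to be {\it similar}. We use two known results.

\begin{itemize}
\item[(A)] \cite{gjll} The sum of $\max\{0,\ \rk\Fix\Phi+\frac12a(\Phi)-1\}$ over the similarity classes in an outer class is at most $\rk F-1$. So fewer than $2\rk F$ terms are positive, and $a(\Phi)\le2\rk F$.
\item[(B)] \cite{zz} (see also \cite[Theorem 1.2]{wz}) Let $f$ be a map of a finite graph that represents $\phi$. Its lifts to the universal cover correspond to the automorphisms $\Phi\in\phi$, and its fixed point classes, empty or not, correspond to their similarity classes. The class of $\Phi$ has fixed point index $1-\rk\Fix\Phi-a(\Phi)$.
\end{itemize}

Recall that $\phi$ is {\it atoroidal} if no positive power fixes a nontrivial conjugacy class. This holds exactly when $F\rtimes_\phi\Z$ is hyperbolic \cite{brink}. In that case every representative $\Phi$ of a nonzero power has $\Fix\Phi=1$, and its index is $1-a(\Phi)$.

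\begin{definition}
An atoroidal $\phi$ is {\it balanced} if there is a constant $C$ such that, for every $k\ge1$, at most $C$ similarity classes of $\Phi\in\phi^k$ have $a(\Phi)\neq a(\Phi^{-1})$.
\end{definition}

Nonzero powers of a balanced $\phi$ are balanced. Our goal is to show that no $\phi$ is balanced. We first reduce to the irreducible case.

\begin{lemma}\label{restrict}
If $\phi$ is balanced and preserves the conjugacy class of a nontrivial free factor $B$, then its restriction to $B$ is balanced.
\end{lemma}

\begin{proof}
The restriction is atoroidal. Call two automorphisms that preserve $B$ {\it $B$-similar} if they are conjugate by some $\iota_b$ with $b\in B$. We start with an observation.

\smallskip
\noindent$(*)$ {\it Let $B$ be a free factor of a free group $E$. In one similarity class of automorphisms of $E$, those that preserve $B$ and have an attracting or repelling point in $\partial B$ form at most $4\rk E$ classes under $B$-similarity.}
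\smallskip

To see this, suppose that $\Psi_i=\iota_{u_i}^{-1}\Psi\iota_{u_i}$ has an attracting point $\xi_i\in\partial B$, for $i=1,2$. Then $u_i\xi_i$ is attracting for $\Psi$. If $u_1\xi_1=vu_2\xi_2$ with $v\in\Fix\Psi$, then $b=u_1^{-1}vu_2$ lies in $B$, since $B$ is malnormal. Moreover $\iota_b^{-1}\Psi_1\iota_b=\Psi_2$. The same applies to repelling points. So there are at most $a(\Psi)+a(\Psi^{-1})$ classes, and (A) gives $(*)$.

Now fix $k$. We must bound the number of $B$-similarity classes of $\Phi\in\phi^k$ such that $\Phi(B)=B$ and $a(\Phi|_B)\neq a(\Phi^{-1}|_B)$. Each such $\Phi$ has an attracting or repelling point in $\partial B$. In addition, either $a(\Phi)\neq a(\Phi^{-1})$, or $\Phi$ has an attracting or repelling point outside $\partial B$. By $(*)$, the first alternative accounts for at most $4C\rk F$ classes.

For the second, let $E$ be the amalgam of three copies of $F$ along $B$. It is a free group in which $B$ and each copy of $F$ are free factors. Each $\Phi$ extends to an automorphism $\Phi^\sharp$ of $E$. These extensions lie in a single outer class, because any two of the $\Phi$ differ by some $\iota_b$ with $b\in B$. An attracting point of $\Phi^{\pm1}$ outside $\partial B$ yields three distinct attracting points of $(\Phi^\sharp)^{\pm1}$. Whether or not $\Fix\Phi^\sharp$ is trivial, $(\Phi^\sharp)^{\pm1}$ then contributes a positive term in (A). Hence $\Phi^\sharp$ lies in one of at most $4\rk E$ similarity classes. Another application of $(*)$ gives a bound independent of $k$.
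\end{proof}

Until Theorem \ref{unbalanced}, assume that $\phi$ is atoroidal and fully irreducible. We use the standard language of train tracks \cite{bh}, and write $f_\#$ for $f$ followed by tightening. After replacing $\phi$ by a power, we have the following (\cite[Theorem 5.1.5]{bfh}, \cite{hm1}).

\begin{itemize}
\item[(C)] There is a train track representative $f:\G\to\G$ of $\phi$ with primitive transition matrix, which multiplies the lengths of legal paths by $\lambda>1$. Up to reversal it has at most one indivisible periodic Nielsen path $\rho$. If $\rho$ exists, then $f_\#(\rho)=\rho$, the ends of $\rho$ are distinct vertices, and $\rho$ crosses some edge exactly once.
\end{itemize}

Let $f':\G'\to\G'$ be such a representative of $\phi^{-1}$, with stretch factor $\mu$. By (C), a fixed point of $f^k$ that is not a vertex is alone in its fixed point class, which therefore has index $\pm1$. The same holds for $f'$.

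Fix $\Phi_0\in\phi$. Let $\tilde f$ and $\tilde f'$ be the lifts to the universal covers that correspond to $\Phi_0$ and $\Phi_0^{-1}$. Let $h:\tilde\G'\to\tilde\G$ be a continuous $F$-equivariant map; it is a quasi-isometry.

A {\it trajectory of $f$} is a sequence $x=(x_j)_{j\in\Z}$ in $\tilde\G$ with $\tilde f(x_j)=x_{j+1}$. A {\it trajectory of $f'$} is a sequence $y$ in $\tilde\G'$ with $\tilde f'(y_{j+1})=y_j$. A trajectory is {\it periodic} if its image in the finite graph is periodic. We call $x$ and $y$ {\it companions} if $d(x_j,h(y_j))$ is bounded.

\begin{lemma}\label{uniform}
There is a constant $D$ such that $d(x_j,h(y_j))\le D$ for all companions $x,y$ and all $j$.
\end{lemma}

\begin{proof}
Fix a point $o\in\tilde\G$. Choose $u_j,v_j\in F$ with $u_jo$ and $v_jo$ uniformly close to $x_j$ and $h(y_j)$. The map $\tilde f$ is Lipschitz, and $\tilde fh\tilde f'$ is at bounded distance from $h$. So $\Phi_0(u_j)^{-1}u_{j+1}$ and $\Phi_0(v_j)^{-1}v_{j+1}$ lie in a fixed finite set.

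In the hyperbolic group $G=\langle F,s\mid sus^{-1}=\Phi_0(u)\rangle$, put $p_j=s^{-j}u_j$ and $q_j=s^{-j}v_j$. Both sequences have uniformly bounded steps, and the fibration takes the value $-j$ on $p_j$ and $q_j$. Hence they are quasi-geodesics with uniform constants. For companions they are at finite distance, so each $p_j$ is uniformly close to some $q_i$. Applying the fibration bounds $|i-j|$. Therefore $u_j^{-1}v_j=p_j^{-1}q_j$ lies in a fixed finite set.
\end{proof}

\begin{lemma}\label{exist}
Assume that $\phi$ is balanced. Then every trajectory of $f$ or of $f'$ has a companion. Moreover, for each open edge $e$ of $\tilde\G$, there are periodic companions $x,y$ such that $x_0\in e$ and no $x_j$ or $y_j$ is a vertex.
\end{lemma}

\begin{proof}
Let $x_0$ project to a fixed point of $f^k$ that is not a vertex. Write $\tilde f^k(x_0)=ux_0$. Then $x_0$ extends to a periodic trajectory with $x_{j+k}=\Phi_0^j(u)x_j$. The point $x_0$ is fixed by the lift of $f^k$ that corresponds to $\Phi=\iota_u^{-1}\Phi_0^k$. Its index is $\pm1$, so $a(\Phi)\neq1$ by (B).

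Suppose that $a(\Phi^{-1})=a(\Phi)$. By (B), the lift $y\mapsto(\tilde f')^k(uy)$, which corresponds to $\Phi^{-1}$, has a fixed point $y_0$. This point extends to a trajectory with $y_{j+k}=\Phi_0^j(u)y_j$. Then $d(x_j,h(y_j))$ is periodic in $j$, and so $x$ and $y$ are companions.

Distinct non-vertex fixed points of $f^k$ give distinct similarity classes. Thus the construction succeeds, with $y_0$ not a vertex, for all but a bounded number of the fixed points of $f^k$. The bound is independent of $k$. Since vertices map to vertices, no $x_j$ or $y_j$ is then a vertex. By primitivity, the number of fixed points of $f^k$ in any given arc tends to infinity with $k$. This proves the second statement.

Now let $w$ be any trajectory of $f$. Choose periodic points as above that are very close to $w_{-N}$, and let $N\to\infty$. This expresses $w$ as a termwise limit of trajectories that have companions. By Lemma \ref{uniform} and a diagonal argument, a subsequence of the companions converges termwise to a companion of $w$. The argument for $f'$ is symmetric.
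\end{proof}

\begin{lemma}\label{expansive}
Let $w,w'$ be trajectories of $f$ such that $d(w_j,w'_j)$ is bounded and $w_0\neq w'_0$. Then $\rho$ exists, and for $j\le0$ it has lifts $\rho_j$ such that $w_j\in\rho_j$ and $\tilde f_\#(\rho_{j-1})=\rho_j$. The distance from $w_j$ to the nearer end of $\rho_j$ tends to $0$ as $j\to-\infty$.
\end{lemma}

\begin{proof}
Let $\sigma_j$ be the segment $[w_j,w'_j]$. It is nondegenerate for $j\le0$, and $\tilde f_\#(\sigma_j)=\sigma_{j+1}$. Its number of illegal turns is bounded and nonincreasing in $j$. So this number has a constant value $m$ for all $j\le j_0$, for some $j_0\le0$. We have $m\ge1$, because legal paths grow. For $j<j_0$, each of the $m+1$ maximal legal subsegments of $\sigma_j$ maps over the corresponding subsegment of $\sigma_{j+1}$, preserving orientation.

Let $\sigma_j^+$ be the smallest union of edges containing $\sigma_j$. There are arbitrarily negative $j<j'\le j_0$ such that $\sigma_j^+$ and $\sigma_{j'}^+$ project to the same oriented path in $\G$. Then a lift $\theta$ of $f^{j'-j}$ maps each maximal legal subsegment of $\sigma_j^+$ over itself, preserving orientation. So $\theta$ has fixed points $p_0,\dots,p_m$, one in each subsegment. No $p_i$ lies at an illegal turn, for otherwise $\theta$ would fix both directions of that turn.

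Each $[p_{i-1},p_i]$ is thus a periodic Nielsen path with one illegal turn, and hence a lift of $\rho$ or its reverse. Since $\rho$ is not closed, distinct lifts have no common endpoint. Therefore $m=1$. Put $\rho_j=[p_0,p_1]$.

The paths $\rho_j$ and $\sigma_j$ lie in $\sigma_j^+$ and share their illegal turn. Each of them has two legs of equal length, since any difference would be multiplied by $\lambda$ at every step. If $\sigma_j$ were longer than $\rho_j$, the excess would grow in the same way. So $w_j$ and $w'_j$ lie on $\rho_j$, at a common distance from its two ends.

Under iteration this distance is multiplied by $\lambda$ at each step. The two points remain on the legs of $\rho_i=\tilde f^{\,i-j}_\#(\rho_j)$ as long as they are distinct, and in particular for $j\le i\le0$. The lift $\rho_i$ is determined by the illegal turn of $\sigma_i$, so it does not depend on $j$. Letting $j\to-\infty$ completes the proof.
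\end{proof}

\begin{theorem}\label{unbalanced}
No atoroidal outer automorphism is balanced.
\end{theorem}

\begin{proof}
Suppose that $\phi$ is balanced. Pass to a power, and restrict to a nontrivial free factor of least rank among those with periodic conjugacy class. By Lemma \ref{restrict}, we may assume that $\phi$ is fully irreducible. We use the notation above.

By (C), there is an open edge $e$ of $\tilde\G$ that lies on at most one lift of $\rho$. Let $x,y$ be periodic companions with $x_0\in e$, as in Lemma \ref{exist}.

The points $y_j$ stay a definite distance from the vertices. Orient the edges containing them compatibly with $\tilde f'$. For $r\in\R$ and large $j$, let $y^r_j$ be the point at signed distance $\mu^{-j}r$ from $y_j$. Define $y_j^r$ for smaller $j$ by applying $\tilde f'$. This gives trajectories $y^r$ of $f'$ with $y^0=y$. Since $f'$ is a train track map,
\begin{equation}\label{leaf} d(y^r_j,y^{r'}_j)=\mu^{-j}|r-r'|\qquad\text{for all } j.\end{equation}

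Let $w$ be a companion of $y^r$. Then $d(w_j,x_j)$ is bounded for $j\ge0$. If $w_0\in e$, then $d(w_j,x_j)=\lambda^jd(w_0,x_0)$, and so $w_0=x_0$. Define
\begin{align*}
U&=\{r\in\R: y^r \text{ has a companion } w \text{ with } w_0=x_0\},\\
V&=\{r\in\R: y^r \text{ has a companion } w \text{ with } w_0\notin e\}.
\end{align*}
By Lemma \ref{exist}, $U\cup V=\R$. Both sets are closed, by Lemma \ref{uniform} and a diagonal argument. The set $U$ contains $0$, and it is bounded by Lemma \ref{uniform} and (\ref{leaf}). Hence $r_-=\min U$ and $r_+=\max U$ belong to $V$.

Thus $y^{r_\pm}$ has a companion $w^\pm$ with $w_0^\pm=x_0$, and a second companion that differs from $w^\pm$ at time $0$. Lemma \ref{expansive} gives lifts $\rho^\pm_j$ containing $w^\pm_j$, for $j\le0$. Both $\rho_0^+$ and $\rho_0^-$ contain $x_0$, so they coincide by the choice of $e$. Since $\tilde f_\#$ is injective on the set of lifts of $\rho$, we have $\rho_j^+=\rho_j^-$ for all $j\le0$.

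It follows that $d(w_j^+,w_j^-)$ is bounded as $j\to-\infty$, and hence so is $d(y_j^{r_+},y_j^{r_-})$. By (\ref{leaf}), $r_+=r_-=0$. In particular $0\in V$, and Lemma \ref{expansive} applies with $w=x$. It shows that the distance from $x_j$ to the set of vertices tends to $0$ as $j\to-\infty$. This is impossible, since $x$ is periodic and avoids the vertices.
\end{proof}

\section{Necessary condition for reciprocality}\label{necessary}

Now let $\phi$ be arbitrary. Some power of $\phi$ has a completely split relative train track representative $f:\G\to\G$, with an invariant filtration $\emptyset=\G_0\subset\G_1\subset\dots\subset\G_N=\G$ \cite{fh}. Each stratum $\overline{\G_r\setminus\G_{r-1}}$ is of one of three kinds:
\begin{itemize}
\item a {\it zero stratum}, which $f$ maps into $\G_{r-1}$;
\item a single edge $e$ with $f(e)=eu$, where $u$ is trivial or a path in $\G_{r-1}$;
\item an {\it exponentially growing stratum}.
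\end{itemize}
The strata of the third kind correspond to the attracting laminations of $\phi$ \cite{bfh}.

Such a stratum, or its lamination, is {\it geometric} if $f|_{\G_r}$ has the following model up to homotopy \cite[Definition 5.1.4]{bfh}. A compact surface $S_r$ is joined to $\G_{r-1}$ by annuli, which run from all but one of its boundary circles to essential loops. The map is $f$ on $\G_{r-1}$ and a pseudo-Anosov homeomorphism on $S_r$. It carries the annuli into their union with $\G_{r-1}$. Whether a lamination is geometric depends neither on the representative nor on the power \cite[Part I]{hm2}.

A conjugacy class $c$ is {\it attracted} to a lamination $\Lambda$ if each finite subpath of a generic leaf occurs in the periodic line of $\phi^k(c)$ for all large $k$. Generic leaves are birecurrent and non-periodic, and they have attracting neighborhoods \cite[Section 3.1]{bfh}. We need four further results.

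\begin{itemize}
\item[(D)] \cite[Theorem F]{hm2} If $\Lambda$ is not geometric, then after passing to a power of $\phi$ there is a free factor system $\A=\{[A_1],\dots,[A_m]\}$, possibly empty, with each $[A_i]$ invariant. It carries exactly those conjugacy classes that are not attracted to $\Lambda$.
\item[(E)] \cite[Theorem 2]{dl} Let $\A$ be a free factor system with each $[A_i]$ invariant. Assume that $\A$ carries every periodic conjugacy class, and that no representative of a positive power of $\phi$ preserves two distinct subgroups from the classes in $\A$. Then $G=F\rtimes_\phi\Z$ is hyperbolic relative to the mapping tori $P_i=A_i\rtimes\Z$.
\item[(F)] \cite{osin} Let $G$ be hyperbolic relative to $P_1,\dots,P_m$. If normal subgroups $N_i\trianglelefteq P_i$ avoid a certain finite set of nontrivial elements, then $G/\langle\!\langle N_1,\dots,N_m\rangle\!\rangle$ is hyperbolic relative to the groups $P_i/N_i$.
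\item[(G)] \cite{hw,agol,mz} Hyperbolic free-by-cyclic groups are conjugacy separable.
\end{itemize}

\begin{lemma}\label{relhyp}
The system $\A$ in {\rm (D)} is not $\{[F]\}$, and it satisfies the hypotheses of {\rm (E)}.
\end{lemma}

\begin{proof}
Realize $\A$ by a subgraph $K$ of a marked graph. Let $\|c\|$ be the number of edges outside $K$ in the circuit representing $c$. A generic leaf $\ell$ of $\Lambda$ does not lie in $K$. Otherwise, by recurrence, some circuit in $K$ would lie in an attracting neighborhood of $\ell$, contrary to (D). So $\A\neq\{[F]\}$, and $\ell$ crosses edges outside $K$ infinitely often.

We claim that $\|\phi^k(c)\|\to\infty$ if $c$ is not carried by $\A$. Suppose instead that $\|\phi^k(c)\|\le L$ for infinitely many $k$. Fix a subpath of $\ell$ with more than $L$ edges outside $K$. Since $c$ is attracted, this subpath contains a full period of $\phi^k(c)$ for all large such $k$. So only finitely many circuits occur, and the periodic line of one of them contains every subpath of $\ell$. Then $\ell$ is periodic, a contradiction.

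The claim shows that periodic classes are carried by $\A$. Suppose that a representative $\Psi$ of a positive power preserves distinct subgroups $A$ and $A'$ from the classes in $\A$. They stabilize distinct components of the preimage of $K$ in the universal cover. For nontrivial $u\in A$ and $u'\in A'$, the number $\|\Psi^k(uu')\|$ is twice the number of edges outside that preimage on the path between these components. It is positive and independent of $k$, contrary to the claim.
\end{proof}

\begin{prop}\label{trace}
Let $G=F\rtimes_\phi\Z$, with fibration $\e$, and assume that some attracting lamination of $\phi$ is not geometric. Then every finite-index subgroup $G'$ of $G$ contains a finite-index subgroup $F_1$ of $F$, and an element $g$ normalizing $F_1$ with $\e(g)>0$, such that
$$\tr\,(g\mid H_1(F_1;\Q))\neq\tr\,(g^{-1}\mid H_1(F_1;\Q)).$$
\end{prop}

\begin{proof}
We may pass to a power of $\phi$, and assume that $G'$ is normal. By Lemma \ref{relhyp} and (E), $G$ is hyperbolic relative to the groups $P_i=A_i\rtimes\Z$, where $F=A_1*\dots*A_m*A'$.

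Choose proper characteristic finite-index subgroups $N_i$ of $A_i$ that lie in $G'$ and avoid the finite set in (F). Denote images in $\bar G=G/\langle\!\langle N_1,\dots,N_m\rangle\!\rangle$ by bars. The groups $P_i/N_i$ are virtually cyclic, so $\bar G$ is hyperbolic. We have $\bar G=\bar F\rtimes\Z$, where $\bar F=\bar A_1*\dots*\bar A_m*A'$ and $\bar A_i=A_i/N_i$. The group $\bar F$ is virtually free, and it is infinite because $\A\ne\{[F]\}$.

Let $\bar F_0$ be a free characteristic finite-index subgroup of $\bar F$ that is contained in the image of $F\cap G'$. Choose $s\in G'$ with $\e(s)>0$. Since $\bar G$ is hyperbolic, $\bar F_0$ has rank at least two and $\bar s$ induces an atoroidal $\psi\in{\rm Out}(\bar F_0)$. Suppose that the two traces in the statement always agree. We will show that $\psi$ is balanced, contrary to Theorem \ref{unbalanced}.

Fix $k\ge1$. Identify the automorphisms in $\psi^k$ with the elements of the coset $\bar F_0\bar s^k$. Similarity then becomes conjugacy by $\bar F_0$, which on this coset is the same as conjugacy in $H=\bar F_0\langle\bar s^k\rangle$. For $z$ in the coset put $\delta(z)=a(z)-a(z^{-1})$. By (B), $\delta$ is nonzero on only finitely many classes.

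Call $z$ {\it peripheral} if it normalizes a conjugate of some $\bar A_i$. Each such conjugate is its own normalizer in $\bar F$ and meets $\bar F_0$ trivially. So it is normalized by at most one element of the coset. Hence there are at most $m[\bar F:\bar F_0]$ peripheral classes, a bound independent of $k$. It suffices to show that $\delta(\bar g)=0$ for each non-peripheral $\bar g$ in the coset.

Apply (G) to $H$. We obtain a finite-index subgroup $\bar F_1$ of $\bar F_0$, characteristic in $\bar F$, with two properties. The coset $\bar F_1\bar g$ contains no peripheral element, and $\delta$ vanishes on all of its elements that are not conjugate to $\bar g$ in $H$. Let $F_1\le F$ be the preimage of $\bar F_1$, and let $g$ be a preimage of $\bar g$. Both lie in $G'$.

The group $\bar F_1$ acts freely on the Bass--Serre tree of $\bar F$. So $F_1$ is the fundamental group of a graph of groups with trivial edge groups, whose underlying graph has fundamental group $\bar F_1$. Its nontrivial vertex groups are conjugates of the $N_i$, one for each $\bar F_1$-conjugacy class of conjugates of the $\bar A_i$. The kernel of the surjection $H_1(F_1;\Q)\to H_1(\bar F_1;\Q)$ is the direct sum of their first homology groups.

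The element $g$ permutes these summands. It preserves none of them, since $\bar F_1\bar g$ has no peripheral element. Thus $g$ and $g^{-1}$ have trace zero on the kernel. Consequently $\bar g$ and $\bar g^{-1}$ have equal traces on $H_1(\bar F_1;\Q)$.

Finally, the Lefschetz formula for a graph with fundamental group $\bar F_1$, together with (B), gives
$$1-\tr\,(\bar g^{\pm1}\mid H_1(\bar F_1;\Q))=\sum_z\,(1-a(z^{\pm1})),$$
where $z$ runs over the $\bar F_1$-conjugacy classes in $\bar F_1\bar g$. Subtracting the two formulas, we get $0=\sum_z\delta(z)=\nu\,\delta(\bar g)$. Here $\nu\ge1$ is the finite number of those classes that are conjugate to $\bar g$ in $H$. Hence $\delta(\bar g)=0$.
\end{proof}

\section{Sufficient condition, and the main theorem}\label{sufficient}

\begin{prop}\label{geom}
If every attracting lamination of $\phi$ is geometric, then $G=F\rtimes_\phi\Z$ is virtually reciprocal with respect to the fibration.
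\end{prop}

\begin{proof}
Pass to a power with a representative $f$ as in Section \ref{necessary}. Let $X_r$ be the mapping torus of $f|_{\G_r}$, and put $X=X_N$. For a geometric stratum, let $M_r$ be the mapping torus of the homeomorphism of $S_r$. Up to homotopy, $X_r$ is obtained by attaching the 3-manifold $M_r$ to $X_{r-1}$ along a union $\partial_-M_r$ of boundary components. The attaching loops are essential, so $\pi_1S_r$ embeds in $F$ and $\pi_1M_r$ embeds in $G$.

We first make these manifolds orientable. By M.~Hall's theorem, $F$ has a characteristic finite-index subgroup $F'$ that meets each $\pi_1S_r$ only in orientation-preserving elements. The orientation subgroup of $\pi_1M_r$ has finite-index image in the virtually cyclic group $G/F'$. Choose a normal finite-index subgroup $G'\supset F'$ of $G$ whose image lies in all of these images. Then every element of $G'\cap\pi_1M_r$ preserves orientation.

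Let $\g$ be a finite-image representation of $G'$. For a space $Z$ mapping to $X$, let $\tau_\g(Z)$ be the torsion of the cover of $Z$ pulled back from $G'$. Each $Z$ that we consider is a mapping torus. Its torsion is therefore defined, and it equals an alternating product of characteristic polynomials on the twisted homology of the fiber. In particular it depends only on the homotopy class of the monodromy.

We prove (\ref{recip}) for $\tau_\g(X_r)$ by induction on $r$. Suppose that the $r$th stratum is not exponentially growing. On the cellular chains of $(\G_r,\G_{r-1})$, the map $f$ sends each cell to a cell or to zero, and so do its lifts. Then $\tau_\g(X_r)/\tau_\g(X_{r-1})$ is a product of factors $\det(I-t^{\e(g)}\g(g))^{\pm1}$ with $\e(g)\neq0$. Each factor satisfies (\ref{recip}).

If the stratum is geometric, then
$$\tau_\g(X_r)\doteq\tau_\g(X_{r-1})\,\tau_\g(M_r)\,/\,\tau_\g(\partial_-M_r).$$
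The cover of $M_r$ is orientable, so $\tau_\g(M_r)$ satisfies (\ref{recip}) by \cite{fkk}. The cover of $\partial_-M_r$ consists of tori, which have trivial torsion.
\end{proof}

The next lemma frees us from the assumption that $\e$ is the fibration.

\begin{lemma}\label{class}
A free-by-cyclic group $G$ that is reciprocal with respect to one nonzero homomorphism $\e:G\to\Z$ is reciprocal with respect to all of them.
\end{lemma}

\begin{proof}
Let $T$ be the algebraic torus of homomorphisms $z:H_1(G)/{\rm torsion}\to\C^*$. Replacing $t^{\e(g)}$ by $z(g)$ in the definition of $W_\g$ gives a rational function $\tau_\g(z)$ on $T$. Up to sign, it does not depend on which generator of infinite order in $H_1(G)$ serves as $x_0$ \cite{wada}. So it specializes to the Wada invariant for every nonzero homomorphism to $\Z$. By (\ref{jac}), it is not identically zero. Put
$$R(z)=\tau_{\bar\g}(z^{-1})/\tau_\g(z).$$

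Let $\chi\in T$ be a point of finite order at which none of the four determinants in $R$ vanishes. Equation (\ref{recip}) for the representation $\chi\otimes\g$ says that $R(\chi t^\e)=\zeta t^j$. Setting $t=1$, we see that $R(\chi)$ is a root of unity.

Such points $\chi$ are Zariski dense in $T$. Hence torsion points are dense in the closure of the graph of $R$ in $T\times\C^*$. By Laurent's theorem \cite{laurent}, an irreducible subvariety of a torus with dense torsion points is a torsion translate of a subtorus. Our subvariety projects birationally to $T$, so $R$ is a root of unity times a character of $T$. Specializing gives (\ref{recip}) for every nonzero homomorphism to $\Z$.
\end{proof}

\begin{theorem}\label{main}
Let $G=F\rtimes_\phi\Z$, and let $\e:G\to\Z$ be any nonzero homomorphism. The following are equivalent.
\begin{enumerate}
\item[\rm(1)] Every attracting lamination of $\phi$ is geometric.
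\item[\rm(2)] $G$ is virtually reciprocal with respect to $\e$.
\item[\rm(3)] $G$ has a finite-index subgroup $G'$ such that every finite-index subgroup of $G'$ has a reciprocal ordinary Alexander polynomial with respect to the fibration.
\end{enumerate}
\end{theorem}

\begin{proof}
Finite-index subgroups of $G$ are free-by-cyclic. So by Lemma \ref{class} we may take $\e$ to be the fibration. Then (1) implies (2) by Proposition \ref{geom}, and (2) implies (3) by Remark \ref{cover}.

Suppose that (1) fails. Given $G'$, choose $F_1$ and $g$ as in Proposition \ref{trace}. The group $F_1\langle g\rangle$ has finite index in $G'$, and its Alexander polynomial is the characteristic polynomial of $g$ on $H_1(F_1)$. If this polynomial were reciprocal, then $g$ and $g^{-1}$ would have the same eigenvalues, with multiplicities, and hence the same trace. So (3) fails.
\end{proof}

\begin{cor}
A fully irreducible $\phi$ is induced by a homeomorphism of a compact surface if and only if $F\rtimes_\phi\Z$ is virtually reciprocal.
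\end{cor}

\begin{proof}
Such a $\phi$ has a single attracting lamination. It is geometric exactly when $\phi$ is induced by a surface homeomorphism \cite[Theorem 4.1]{bh}.
\end{proof}

\section{Groups of hyperbolic 3-manifolds}\label{manifolds}

Let $\pi$ be a group with a presentation of deficiency one, and let $\e:\pi\to\Z$ be nonzero. Assume that $\pi$ has a free-by-cyclic subgroup $G=F\rtimes_\phi\Z$ of finite index. By Remark \ref{simple} the presentation complex is aspherical, so $\pi$ is torsion-free of cohomological dimension two. By Remark \ref{cover} and Theorem \ref{main}, $\pi$ is virtually reciprocal exactly when every attracting lamination of $\phi$ is geometric.

\begin{cor}\label{hyp}
If $\pi$ is word-hyperbolic, then no finite-index subgroup of $\pi$ is reciprocal.
\end{cor}

\begin{proof}
Here $\phi$ is atoroidal. The lowest stratum of a representative is therefore exponentially growing. It is not geometric, since a boundary circle of the surface would give a periodic conjugacy class.
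\end{proof}

\begin{theorem}\label{three}
Assume that $\pi$ does not split over a virtually abelian subgroup. Then $\pi$ is virtually reciprocal if and only if it is the fundamental group of a complete hyperbolic 3-manifold of finite volume.
\end{theorem}

\begin{proof}
Suppose that $\pi$ is the group of such a manifold. The orientation subgroup of $G$ is free-by-cyclic, so the corresponding cover fibers, by Stallings' fibration theorem. This subgroup is reciprocal by \cite{fkk} and Lemma \ref{class}.

Conversely, suppose that $\pi$ is virtually reciprocal. We first show that no finite-index subgroup splits over a virtually abelian subgroup. If one does, the algebraic torus theorem \cite{ds} leaves three possibilities for $\pi$. It is virtually polycyclic, or it has a non-elementary Fuchsian quotient with virtually polycyclic kernel, or it splits over a virtually polycyclic subgroup.

The first is excluded because $\pi$ contains $F$. The second implies the third: since $\pi$ is torsion-free of dimension two, either the Fuchsian quotient is virtually free, or $\pi$ is a closed surface group. Finally, virtually polycyclic subgroups of a virtually free-by-cyclic group are virtually abelian. So the third possibility contradicts the hypothesis.

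Now pass to a power of $\phi$ with a representative as in Section \ref{necessary}, and consider the top stratum. It is not a zero stratum, because $f$ is onto. Suppose that it is a single edge. Collapse the lifts of all other edges in $\tilde\G$. The group $G$ acts on the resulting tree with cyclic edge stabilizers and no global fixed point, which we have just excluded.

So the top stratum is exponentially growing, and it is geometric by Theorem \ref{main}. Hence $G$ is the fundamental group of a graph of groups whose edge groups are torus or Klein bottle groups. One vertex group is $\pi_1M_N$, and the others are mapping tori of proper free factors of $F$. As $G$ does not split, it is equal to a vertex group, and this must be $\pi_1M_N$.

By Thurston's theorem, the interior of $M_N$ is hyperbolic of finite volume. Mostow--Prasad rigidity, applied to a normal finite-index subgroup of $\pi$ inside $G$, gives a homomorphism from $\pi$ onto a lattice in ${\rm Isom}\,\mathbb H^3$ with finite kernel. Since $\pi$ is torsion-free, the kernel is trivial and the quotient of $\mathbb H^3$ is a manifold.
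\end{proof}

\begin{cor}\label{knots}
A group is the group of a hyperbolic knot in $S^3$ if and only if
\begin{enumerate}
\item[\rm(i)] it has a presentation of deficiency one and is virtually free-by-cyclic;
\item[\rm(ii)] it does not split over a virtually abelian subgroup;
\item[\rm(iii)] it is normally generated by an element of a subgroup isomorphic to $\Z^2$; and
\item[\rm(iv)] it is reciprocal with respect to its abelianization.
\end{enumerate}
\end{cor}

\begin{proof}
A hyperbolic knot group satisfies (i) by \cite{wise}. It satisfies (ii) because the exterior contains no essential sphere, disk, annulus or torus. A meridian gives (iii), and (iv) is Poincar\'e duality.

Conversely, (i) and (iii) imply that the abelianization is $\Z$. By Theorem \ref{three}, the group is that of a cusped hyperbolic 3-manifold $M$. A subgroup isomorphic to $\Z^2$ consists of parabolic translations. So the normal generator is peripheral and preserves orientation, and $M$ is orientable. Since $H_1(M)\cong\Z$, there is just one cusp. The normal generator is primitive in the cusp group, because it generates $H_1(M)$. Dehn filling along it gives a simply connected closed manifold, which is $S^3$ by Perelman's theorem.
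\end{proof}

\begin{remark}\label{scope}
We have not proved a converse for groups that are not virtually free-by-cyclic. However, that hypothesis holds for every virtually special group of deficiency one that has vanishing first $L^2$-Betti number and is not virtually abelian. Such a group virtually maps onto $\Z$ with finitely generated kernel \cite{kielak}, and the kernel is free \cite{koch}.

The Betti number vanishes for every group $\langle a,b\mid r\rangle$ with $r$ nontrivial and not a proper power \cite{dicks}. So Corollary \ref{hyp} applies to each such group, other than $\Z$, that is hyperbolic and virtually special. This includes the $C'(1/6)$ small cancellation groups among them \cite{wise,agol}. According to the recent preprint \cite{openai}, every hyperbolic one-relator group is virtually special.
\end{remark}

\end{document}
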